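\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}

\title[Free orthogonal quantum group factors]{The free orthogonal quantum group factors are nonisomorphic for large $N$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L^\infty(O_N^+)$ be the $\mathrm{II}_1$-factor of the free orthogonal quantum group. We prove that its $1$-bounded entropy is $N^2/4+O(\log N)$ as $N\to\infty$. Hence there is an $N_0$ such that $L^\infty(O_N^+)$ and $L^\infty(O_{N'}^+)$ are not isomorphic whenever $N\geq N_0$ and $N'\neq N$. The same holds for the reduced $C^*$-algebras. For large $N$ these factors have finite, nonzero $1$-bounded entropy, and therefore trivial fundamental group.
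\end{abstract}
\maketitle

\section*{Introduction}

Wang's free orthogonal quantum group $O_N^+$ [24] is defined by the universal $N\times N$ unitary matrix $(u_{ij})$ with selfadjoint entries. Its Haar state $\varphi$ is a trace, and the associated von Neumann algebra $L^\infty(O_N^+)$ is a $\mathrm{II}_1$-factor for $N\geq3$ [21]. Up to a small error, a microstate for the $u_{ij}$ is an $Nk\times Nk$ unitary matrix whose $k\times k$ blocks are selfadjoint and have joint moments close to those of $\varphi$.

The isomorphism problem for these factors asks whether $L^\infty(O_N^+)$ determines $N$. They are usually compared with the free group factors, which according to [18] are all isomorphic to one another. For $O_N^+$ the question is nontrivial even for the reduced $C^*$-algebras, since their $K$-groups do not depend on $N$ [23]. We know of no result in the literature that distinguishes two of the factors.

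Jung showed in [13] that if the $\epsilon$-covering entropy of the microstates of a suitable generating set is at most $|\log\epsilon|$ plus a constant, then the same is true for every generating set. Such algebras are called strongly $1$-bounded. Hayes [9] turned the constant into a numerical invariant, the $1$-bounded entropy $h(M)$, which measures the number of microstates modulo unitary conjugation. Brannan, Collins and Vergnioux [4] proved that $L^\infty(O_N^+)$ has microstates for $N\geq4$. Brannan and Vergnioux [5], using the rank theorem of [14] and [19], proved that it is strongly $1$-bounded, and so is not a free group factor. Together these results give $0\leq h(L^\infty(O_N^+))<\infty$ for $N\geq 4$. Whether $h$ can be finite and nonzero for any algebra at all is recorded as an open question in [10] and [16].

We prove that
\[
h(L^\infty(O_N^+))=\frac{N^2}{4}+O(\log N).
\]
The error is smaller than the gap between consecutive values of $N^2/4$, so the entropy is eventually strictly increasing. This settles the isomorphism problem, for both the factors and the reduced $C^*$-algebras, for all but finitely many pairs $(N,N')$. We have not computed the threshold, and the argument does not decide small cases such as $(3,4)$.

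We count the microstates by weighting Haar measure on the unitary group with a penalty, of strength $\beta$, for the failure of the blocks to be selfadjoint. For $\beta=0$ the total weight is known, and its derivative in $\beta$ is governed by the mean penalty. We work only with limiting laws that are invariant under left and right translation by $O_N^+$, which forces them to converge to $\varphi$ as $\beta\to\infty$. The symmetry plays a role like that of center symmetry in [6]. An optimal invariant law satisfies a Schwinger--Dyson equation. We do not show that this equation has a unique solution. We show that every invariant solution has almost the same mean penalty, for all $\beta$. To leading order the value is the one suggested by replacing the real structure with a random one, in the spirit of [17]. The key step is an identity for the Temperley--Lieb braiding, which makes the error terms summable uniformly in $\beta$.

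After fixing notation, we derive the Schwinger--Dyson equation in Section 1 and the braiding estimate in Section 2. Section 3 finds the mean penalty up to a relative error of order $N^{-2}$, and Section 4 shows that this error decays as $\beta\to\infty$. Section 5 passes from volumes to covering numbers and proves the main theorem. Section 6 contains the nonisomorphism results.

\section*{Notation}

Until Section 6, $N$ exceeds a sufficiently large absolute constant. The constants $C,c>0$, and those implicit in $\lesssim$, $\asymp$ and $O(\cdot)$, are absolute. Those in $O_N(\cdot)$ may depend on $N$. We put $n=Nk$ and define $q\in(0,1)$, $\nu$ and $\kappa$ by
\[
q+q^{-1}=N,\qquad \nu=q/N,\qquad \kappa=1-N^{-2}.
\]
Thus $1-\nu=(qN)^{-1}$ and $\nu(1-\nu)=N^{-2}$.

Let $\mathcal U$ be the universal $C^*$-algebra generated by the entries $u_{ij}$ of an $N\times N$ unitary $U$. These entries are not assumed selfadjoint. Let $\mathcal P$ be the $*$-algebra they generate, and put $\bar U=(u_{ij}^*)$. A \emph{law} is a tracial state $\tau$ on $\mathcal U$. The laws form a weak$^*$ compact metrizable space containing $\varphi$. A matrix in the unitary group $\mathrm U(n)\subset M_N(M_k(\mathbb C))$ has a law, and $\Gamma_k(\mathcal O)$ is the set of those whose law lies in $\mathcal O$. With Haar probability measure on $\mathrm U(n)$, define
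\[
\chi(\tau)=\inf_{\mathcal O\ni\tau}\ \limsup_{k\to\infty}\ n^{-2}\log \mathrm{Haar}(\Gamma_k(\mathcal O)),
\]
where $\mathcal O$ is open. This function is upper semicontinuous and nonpositive.

Given a law $\tau$, let $M$ be its GNS von Neumann algebra. We also write $\tau$ for the normalized trace on $M_N(M)$, and $\langle H,K\rangle=\tau(H^*K)$. For a Hilbert $M$-bimodule $\mathcal K$, give $M_N(\mathcal K)$ the norm $|X|_2^2=N^{-1}\sum\|X_{ab}\|^2$. We identify $\mathcal K$ with the scalar matrices, and $E$ is the orthogonal projection onto them. The transpose $X^t$ only exchanges the two matrix indices.

The algebraic tensor product $\mathcal D_0=M_N(\mathcal P)\odot M_N(\mathcal P)^{op}$ is spanned by products $L_HR_K$ of left and right multiplications, and it acts on $M_N(\mathcal K)$. We use the bimodules $L^2M$ and $L^2M\otimes L^2M$, and $\|\cdot\|$ on $\mathcal D_0$ is the larger of the two operator norms. The second bimodule gives the von Neumann algebra $\mathcal D=M_{N^2}(\mathbb C)\otimes M\bar\otimes M^{op}$, with normalized trace $\tr$ and $2$-norm $\|\cdot\|_2$. Note that $\tr E=N^{-2}$ and $\|L_H\|_2=\|R_H\|_2=|H|_2$. Let $\mathbb E$ be the conditional expectation on $\mathcal D$ that applies $\tau$ to the factor $M^{op}$. The \emph{flip} $\mathcal B\mapsto\mathcal B'$ is the trace-preserving linear antiautomorphism with $L_H'=R_H$. On $M_N(L^2M)$ it satisfies $\tau(\mathcal B(H)K)=\tau(H\mathcal B'(K))$.

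For $H\in M_N(\mathcal P)$, the derivative $DH\in\mathcal D_0$ is defined by the Leibniz rule from $DU[X]=XU$ and $DU^*[X]=-U^*X$.

\section{Invariant laws}

A noncrossing pairing $\pi$ of $j$ points defines a vector in $(\mathbb C^N)^{\otimes j}$, the product of Kronecker deltas along its pairs. Write $\hat\pi$ for its normalization and $TL_j$ for the span of these vectors. We use the following results of Banica [1]. The $\hat\pi$ are linearly independent. The space $TL_j$ consists of the fixed vectors of the $j$th tensor power of the fundamental representation of $O_N^+$. Finally, $\sum_iu_{ii}$ is standard semicircular under $\varphi$. Note that $\dim TL_j\leq2^j$, and that $TL_j=0$ for odd $j$.

Let $v$ and $w$ be the fundamental matrices of two copies of $O_N^+$. Consider the $*$-homomorphism $U\mapsto vUw$, that is, $u_{ij}\mapsto\sum v_{ia}\otimes u_{ab}\otimes w_{bj}$.

\begin{definition}
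A law $\tau$ is \emph{invariant} if $(\mathrm{id}\otimes\tau\otimes\mathrm{id})(P(vUw))=\tau(P)1$ for all $P\in\mathcal P$. A \emph{field} is an $H\in M_N(\mathcal P)$ such that $H(vUw)=vH(U)v^*$.
\end{definition}

Equivalently, $\tau$ is invariant if, for every choice of $\iota_1,\ldots,\iota_j\in\{1,*\}$, the tensor $\tau(u_{r_1c_1}^{\iota_1}\cdots u_{r_jc_j}^{\iota_j})$ lies in $TL_j\otimes TL_j$. The invariant laws form a compact set.

\begin{lemma}
The only invariant law under which $U=\bar U$ is $\varphi$. There is an invariant law with $\chi=0$.
\end{lemma}

\begin{proof}
The first assertion is uniqueness of the Haar state. For the second, realize a Haar unitary in $\mathrm U(n)$ as the polar part of a complex Gaussian matrix. The blocks of the Gaussian matrix converge to a free circular family $\mathbf c=(c_{ij})$, whose moment tensors lie in $TL_j\otimes TL_j$ by the free Wick formula. This invariance passes to $\mathbf cf(\mathbf c^*\mathbf c)$ for polynomials $f$, and then to the polar part of $\mathbf c$. Since $\mathbf c$ has no kernel, the law of the Haar unitary converges in probability to the law of that polar part, which therefore has $\chi=0$.
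\end{proof}

Define $\theta\in\mathcal D_0$ by
\[
\theta H=(U^*H)^tU^*,\qquad\text{that is,}\qquad(\theta H)_{br}=\sum_{a,c}u_{ac}^*H_{ab}u_{rc}^*.
\]
It is unitary, with $\theta^{-1}H=U(HU)^t$, $(\theta H)^*=\theta^{-1}(H^*)$ and $\theta'=\theta$. It plays the part of the edge-reversing operator in [5]. Substituting $vUw$ for $U$ shows that the fields form a $*$-algebra stable under $\theta^{\pm1}$ and $E$. Put
\begin{gather*}
\Delta=2+\theta+\theta^{-1},\qquad z=1-\theta1=(U-\bar U)U^*,\qquad \xi=z-z^*=(1+\theta^{-1})z,\\
s=\tfrac12E(z+z^*)=\tfrac12E(zz^*),\qquad \epsilon=|z|_2=|U-\bar U|_2.
\end{gather*}
Thus $\epsilon^2=2\tau(s)$. The Leibniz rule gives
\begin{gather}
D(\theta H)=\theta\,DH-\theta R_H-L_{\theta H},\qquad
D(\theta^{-1}H)=\theta^{-1}DH+\theta^{-1}L_H+R_{\theta^{-1}H},\label{Dtheta}\\
D\xi=\Delta-L_z-R_{z^*},\qquad
Ds=\tfrac12E\big(R_{z^*}(1+\theta)-L_z(1+\theta^{-1})\big).\label{Ds}
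\end{gather}
For the last formula, write $s=\frac12E(ZZ^*)$ with $Z=U-\bar U$, and use $DZ[X]=(X+\theta X)U$ and $DZ^*[X]=-U^*(X+\theta^{-1}X)$. It implies $\tau(Ds[H])=-\tau(\xi H)$.

For $\beta\geq0$ let
\[
\Phi(\beta)=\max\Big\{\chi(\tau)-\frac\beta2\,\tau(s):\ \tau\text{ invariant}\Big\},
\]
and choose a maximizer $\tau_\beta$. By Lemma 1.2, $\Phi$ is finite and $\Phi(0)=0$. It is convex and Lipschitz, and $-\tau_\beta(s)/2$ is a subgradient at $\beta$. Hence
\begin{equation}\label{integrate}
\Phi(\beta)=-\frac12\int_0^\beta\tau_b(s)\,db.
\end{equation}
The next lemma is an equivariant form of the Schwinger--Dyson equation for maximizers of free entropy; compare [12, Section 7].

\begin{lemma}
If $\tau=\tau_\beta$, then $\frac\beta2\,\tau(\xi H)+\tr DH=0$ for every field $H$.
\end{lemma}

\begin{proof}
By linearity we may assume that $H^*=-H$. The equation $\dot U_t=H(U_t)U_t$, $U_0=U$, defines a one-parameter automorphism group $\phi_t$ of $\mathcal U$. Since $H$ is a field, $vU_tw$ solves the same equation with initial value $vUw$. So $\tau\circ\phi_t$ is invariant.

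The equation also defines a flow on $\mathrm U(n)$. Its divergence for Haar measure is $n^2\tr DH$, evaluated at the law of the matrix, and $\tr DH$ is a continuous function of the law. A change of variables gives
\[
\chi(\tau\circ\phi_t)=\chi(\tau)+\int_0^t\tr_{\tau\circ\phi_r}(DH)\,dr.
\]
Now differentiate the maximized quantity at $t=0$.
\end{proof}

We will apply this to certain infinite series of fields.

\begin{definition}
An operator $\mathcal B\in\mathcal D_0$ is \emph{admissible} if $\mathcal B$ and $\mathcal B^*$ map fields to fields. Put $[\mathcal B]=\|\mathcal B\|+b$, where $b$ is the least constant such that
\[
\|D(\mathcal CH)-\mathcal C\,DH\|_2\leq b|H|_2\qquad\text{for }\mathcal C\in\{\mathcal B,\mathcal B^*\}\text{ and }H\in M_N(\mathcal P).
\]
A series of admissible operators that converges absolutely for $[\,\cdot\,]$ is also called admissible.
\end{definition}

The quantity $[\,\cdot\,]$ is submultiplicative. Differentiating term by term extends Lemma 1.3 to $\mathcal BH$, for any admissible series $\mathcal B$ and field $H$. By \eqref{Dtheta}, a product of $j$ factors $\theta^{\pm1}$ and any number of contractions from $\mathrm{span}\{1,E\}$ has $[\,\cdot\,]\leq1+2j$.

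\section{A resolvent estimate from the braiding}

In this section $\tau$ is any invariant law. For $\lambda\in\mathbb C$ with $|\lambda|<1$, put
\[
Q=1-qNE,\qquad G=G_\lambda=(1+\lambda Q\theta)^{-1}.
\]
The operator $Q$ is a selfadjoint contraction with eigenvalues $1$ and $-q^2$, and $Q^{-1}=1-q^{-1}NE$. Both $G$ and $G'=(1+\lambda\theta Q)^{-1}=Q^{-1}GQ$ are admissible, with $[\,\cdot\,]\lesssim(1-|\lambda|)^{-2}$. We will show that $\mathbb EG$ stays close to $1$ on the whole disc.

Let $\cup_i$ insert the vector $\sum_ae_a\otimes e_a$ at legs $i,i+1$ of a tensor, and let $\cap_i=\cup_i^*$. We first need a bound on coefficients. Its proof uses the single-clasp form of the Jones--Wenzl recursion [7].

\begin{lemma}
If $\eta=\sum a_\pi\hat\pi\in TL_j$, then $\sum|a_\pi|\leq3^j\|\eta\|$.
\end{lemma}

\begin{proof}
We show by induction that the bound is $3^{j-m+1}\|\eta\|$ when $1\leq m\leq j+1$ and $\cap_i\eta=0$ for all $i<m$. This is clear for $j=0$. If $m\geq j>0$, then $\eta=0$, because every noncrossing pairing joins two neighbors.

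For $m<j$, put $[i]_q=(q^{-i}-q^i)/(q^{-1}-q)$, $\eta_1=\cap_m\eta$, and
\[
\eta_2=\eta-\sum_{i=1}^m(-1)^{m-i}\frac{[i]_q}{[m+1]_q}\cup_i\eta_1.
\]
We have $\cap_i\eta_1=0$ for $i<m-1$. So for $i,l\leq m$, the vector $\cap_l\cup_i\eta_1$ is $N\eta_1$ if $i=l$, is $\eta_1$ if $|i-l|=1$, and is $0$ otherwise. Since $[l-1]_q+[l+1]_q=N[l]_q$, we get $\cap_l\eta_2=0$ for $l\leq m$. In particular $\eta_2\perp\eta-\eta_2$, so $\|\eta_2\|\leq\|\eta\|$.

Now $\|\eta_1\|\leq\sqrt N\|\eta\|$, and $\cup_i$ multiplies the $\ell^1$-norm of the coefficients by $\sqrt N$. Also $N\sum_{i\leq m}[i]_q/[m+1]_q\leq Nq/(1-q)\leq2$. Induction applied to $\eta_2$ and $\eta_1$ gives the bound $(3^{j-m}+2\cdot3^{j-m})\|\eta\|$.
\end{proof}

\begin{lemma}
We have $\mathbb EG=1+L_B$ for an element $B\in M_N(M)$ with $|B|_2\lesssim|\lambda|N^{-2}$. Moreover
\[
B=-\nu+\zeta,\qquad\zeta=\gamma+\mathcal Lz,
\]
where $\gamma\in\mathbb C$, $\mathcal L$ is admissible, and
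\[
|\gamma|\lesssim N^{-2}(\epsilon+|1-\lambda|),\qquad\|\mathcal L\|\lesssim N^{-2},\qquad[\mathcal L]\lesssim N.
\]
\end{lemma}

\begin{proof}
Let $Q_i=1-q\cup_i\cap_i$ on $(\mathbb C^N)^{\otimes(j+1)}$, and let $\Pi=Q_j\cdots Q_1$. Iterating the formula for $\theta$, we find that the $(l_{j+1},d)$ entry of $(Q\theta)^jH$ is
\[
\sum\Pi(l_2,\ldots,l_{j+1},d\,;\,b,r_1,\ldots,r_j)\
u^*_{l_jc_j}\cdots u^*_{l_1c_1}\,H_{l_1b}\,u^*_{r_1c_1}\cdots u^*_{r_jc_j}.
\]
Applying $\mathbb E$ replaces the word on the right by $T_j(r;c)=\tau(u^*_{r_1c_1}\cdots u^*_{r_jc_j})$, which lies in $TL_j\otimes TL_j$. So odd $j$ contribute nothing.

Up to a scalar, $Q_i$ is the Temperley--Lieb crossing, and a strand slides across a cup as in [15]. Explicitly, the relations
\[
Q_i\cup_{i+1}=\cup_{i+1}-q\cup_i,\qquad Q_{i+1}\cup_i=\cup_i-q\cup_{i+1},\qquad Q_{i+1}\cup_{i+1}=-q^2\cup_{i+1}
\]
give $Q_{i+1}Q_i\cup_{i+1}=-q\cup_i$. Removing one pair of neighbors at a time, we obtain
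\[
\Pi(e_b\otimes\eta)=(-q)^{j/2}\,\eta\otimes e_b\qquad(\eta\in TL_j).
\]
Hence $\mathbb E((Q\theta)^j)=L_{B_j}$ for even $j\geq2$, where
\[
(B_j)_{l_{j+1}l_1}=(-q)^{j/2}\sum_{l_2,\ldots,l_j}\sum_cT_j(l_2,\ldots,l_{j+1};c)\,u^*_{l_jc_j}\cdots u^*_{l_1c_1},
\]
and $B=\sum_j\lambda^jB_j$. As a matrix, $T_j$ is a contraction, since its transpose is $\mathrm{id}\otimes\tau$ applied to a unitary. Its rank is at most $2^j$. By Lemma 2.1,
\[
T_j=\sum t_{\pi\sigma}\,\hat\pi\otimes\hat\sigma,\qquad\sum|t_{\pi\sigma}|\leq18^j.
\]

Fix $\sigma$, and consider $W_\sigma(l)=\sum_c\hat\sigma(c)u^*_{l_jc_j}\cdots u^*_{l_1c_1}$, with the $\ell^2$-norm over $l$. Take the leftmost pair of neighboring letters joined by $\sigma$, and substitute $\sum_cu^*_{ac}u^*_{bc}=\delta_{ab}-z_{ab}$. The first term is a shorter expression of the same kind, with a normalized cup inserted. The second is $-Jz$, where $JH$ is the word with $H_{ab}$ in place of the pair.

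The map $J$ is an isometry on $M_N(\mathcal K)$ for every $\mathcal K$. Indeed, every letter to the left of the pair has its partner to the right of the pair. So $J$ is a composition of the following isometries:
\begin{itemize}
\item $H\mapsto(N^{-1/2}H_{ab})_{a,b}$;
\item $X\mapsto(N^{-1/2}u^*_{lc}X)_{l,c}$, once for each letter on the left;
\item insertions of normalized cups, for the pairs of letters on the right;
\item $(X_c)_c\mapsto(\sum_cX_cu^*_{lc})_l$, once for each letter on the right.
\end{itemize}
By induction, $W_\sigma=\hat\sigma-\sum_{i=1}^{j/2}J_iz$ for isometries $J_i$ of this form, with further cups inserted.

Next, the vectors $\hat\pi(\cdot,l_{j+1})$ are orthogonal and have squared norm $N^{-1}$. So contraction with $\hat\pi$ has norm at most $N^{-1}$ as a map into $(M_N(\mathcal K),|\cdot|_2)$, and it sends $\hat\sigma$ to a scalar matrix. Therefore
\[
B_j=\gamma_j+\mathcal L_jz,\qquad\gamma_j\in\mathbb C,\qquad|\gamma_j|+\|\mathcal L_j\|\leq j\,18^jq^{j/2}N^{-1}.
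\]
Here the $t_{\pi\sigma}$ are regarded as fixed coefficients. In each term of $\mathcal L_j$, the row indices are contracted along a noncrossing diagram, and so are the column indices. Taking the adjoint rotates these diagrams. Hence $\mathcal L_j$ is admissible.

To bound $[\mathcal L_j]$, note that $\|\mathcal C\|_2^2$ is the average of $|\mathcal CX|_2^2$ over the unit vectors $X=\sqrt N\,e_{ab}\otimes(1\otimes1)$. Each factor of $J$ or $J^*$ that contains a letter is a sum of at most $N^2$ terms. The derivative of one term in the direction $X$ has norm at most $\sqrt N$, as a map from $L^2M$-valued to $L^2M\otimes L^2M$-valued tensors. All other factors are contractions. Thus $[\mathcal L_j]\lesssim N^3j^2\,18^jq^{j/2}N^{-1}$. Summing over even $j\geq2$ gives the bounds on $B$ and on $\mathcal L=\sum\lambda^j\mathcal L_j$.

Finally, $\gamma_j=(-q)^{j/2}N^{-1}\Tr(\varrho T_j)$, where $\varrho$ is the cyclic shift of the legs by one place. Applying $\tau$ to the expansion of $W_\sigma$, with the legs numbered in reverse, gives $\|T_j\hat\sigma-\hat\sigma\|\leq j\epsilon$. By Lemma 2.1, $\Tr(\varrho T_j)$ is within $j6^j\epsilon$ of the trace of $\varrho$ on $TL_j$. That trace is the number of noncrossing pairings fixed by the shift, which is $1$ for $j=2$ and $0$ for $j>2$. So $\sum\lambda^j\gamma_j=-\lambda^2\nu+O(N^{-2}\epsilon)$, as required.
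\end{proof}

\begin{corollary}
For every invariant law and $0<p\leq1$,
\[
\tr\frac{p}{\Delta+p}\leq N^{-2}+C\sqrt p,\qquad|\tr\log(\Delta+p)|\lesssim\sqrt p+N^{-2}\log(2/p).
\]
\end{corollary}

\begin{proof}
For $0<\lambda<1$ put $\omega(\lambda)=\re\tr(1+\lambda\theta)^{-1}$. The operator $(1+\lambda\theta)^{-1}-G$ has norm at most $2\lambda/(1-\lambda)$. It factors through $E$, so its support projection has trace at most $N^{-2}$. Compress to that projection, and use $\re G\geq0$ and $\tr G=1+\tau(B)$. This gives
\[
|\omega(\lambda)-1|\lesssim\frac{N^{-2}\lambda}{1-\lambda},\qquad\omega(\lambda)\leq C+\frac{N^{-2}}{1-\lambda}.
\]
Choose $\lambda$ with $p=(1-\lambda)^2/\lambda$. Then $\Delta+p=|1+\lambda\theta|^2/\lambda$ and $1-\lambda\asymp\sqrt p$. The assertions follow from
\[
\tr\frac p{\Delta+p}=\frac{1-\lambda}{1+\lambda}(2\omega(\lambda)-1),\qquad
\tr\log|1+\lambda\theta|=\int_0^\lambda(1-\omega(r))\frac{dr}r.\qedhere
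\]
\end{proof}

\section{The mean penalty}

In this section and the next, $\beta\geq N^{-2}$ and $\tau=\tau_\beta$. We will show that $\tau(s)$ is close to
\[
s_0=1+\frac\kappa\beta-\sqrt{1+\frac{1-4N^{-2}}{\beta^2}}.
\]
Put $d=s-s_0$, a selfadjoint field with values in $M$. Define $\lambda_0\in(0,1)$ by $\beta(\lambda_0^{-1}-\lambda_0)=2-4\nu$. Using $\nu(1-\nu)=N^{-2}$, one checks that
\begin{equation}\label{s0}
1-s_0=\lambda_0-\frac{\nu(1+\nu)}\beta=\frac1{\lambda_0}-\frac{(1-\nu)(2-\nu)}\beta.
\end{equation}
Let $m=1-\lambda_0$, and let $\Omega$ be the closed disc with center $\lambda_0$ and radius $m/2$. We have $m/\lambda_0\asymp\beta^{-1}$, $m\asymp\min(1,\beta^{-1})$ and $|s_0|\lesssim m$. On $\Omega$, both $1-|\lambda|$ and $|1-\lambda|$ are comparable to $m$. So Lemma 2.2 gives
\begin{equation}\label{zeta}
|\zeta|_2\lesssim N^{-2}(\epsilon+m)\qquad(\lambda\in\Omega).
\end{equation}

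For a vector $g$ in a bimodule $\mathcal K\subset M_N(\mathcal K)$, define
\[
K=Gg,\qquad y=EK,\qquad x=\lambda E\theta K,\qquad Ag=A_\lambda g=x+y.
\]

\begin{lemma}
We have $g=y-q^2x$ and $(1+\lambda\theta)K=Ag$, and
\begin{equation}\label{energy}
\re\langle g,Ag\rangle=\frac{1+q^2}2(1-|\lambda|^2)|K|_2^2+\frac{1-q^2}2|Ag|_2^2.
\end{equation}
Moreover $A'=A$ and $\mathbb EA=\nu^{-1}L_{E\zeta}E$.
\end{lemma}

\begin{proof}
The equation for $K$ reads $K+\lambda\theta K=g+(1+q^2)x$. Applying $E$ gives the first two assertions. They imply $\lambda\theta K=x-(K-y)$, and taking norms gives $|y|_2^2-|x|_2^2=(1-|\lambda|^2)|K|_2^2$. Since $g=\frac{1+q^2}2(y-x)+\frac{1-q^2}2(y+x)$, we get \eqref{energy}.

We also have $A=\nu^{-1}EGE-q^{-2}E$. The last two assertions follow from $G'=Q^{-1}GQ$, $QE=-q^2E$ and Lemma 2.2.
\end{proof}

\begin{lemma}
Let $g$ be a field with $Eg=g$, and let $0<|\lambda|<1$. Then
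\begin{equation}\label{main}
\tau(d\,Ag)-t(\lambda)\big(\tau(Ag)-a(\lambda)\tau(g)\big)=\beta^{-1}\err_\lambda(g),
\end{equation}
where
\begin{gather*}
t(\lambda)=\frac{(\lambda-\lambda_0)(1-q^2\lambda\lambda_0)}{(1+q^2)\lambda\lambda_0},\qquad
a(\lambda)=\frac{1+\lambda\lambda_0}{1-q^2\lambda\lambda_0},\\
\err_\lambda(g)=\tau\big(\zeta\,((2-\nu)x-\nu y-K)\big)+\tr\big((1-\lambda\theta)G\,Dg\big).
\end{gather*}
\end{lemma}

\begin{proof}
Put $K^+=\lambda\theta K=x+y-K$. We apply Lemma 1.3 to $V=K-K^+$. Since $\theta'=\theta$, we have $\tau(\xi V)=\tau(\theta^{-1}V)-\tau(\theta V)$. Write $V=Ag-2K^+$ in the first term and $V=2K-Ag$ in the second. This gives
\begin{equation}\label{xiV}
\tfrac12\tau(\xi V)=\tau((1-s)Ag)-\lambda\tau(y)-\lambda^{-1}\tau(x).
\end{equation}

Differentiating $K+QK^+=g$ by means of \eqref{Dtheta} gives
\[
DK=G\,Dg+(1-G)R_K+GQL_{K^+}.
\]
Since $V=(1+Q^{-1})K-Q^{-1}g$, it follows that
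\[
\tr DV=\tr((1-\lambda\theta)G\,Dg)+\tr\big(Q^{-1}(1-G)(1+Q)L_K\big)+\tr\big((1+Q^{-1})GQL_{K^+}\big),
\]
where we applied the flip to the middle term. In the last two terms we may replace $G$ by $\mathbb EG=1+L_B$. For any $H$ we have
\[
\tr(EL_BL_H)=\tr(L_BEL_H)=N^{-2}\tau(BH),\qquad\tr(EL_BEL_H)=N^{-2}\tau(B\,EH),
\]
and hence
\begin{gather*}
\tr(Q^{-1}L_BL_H)=\nu\,\tau(BH),\qquad\tr(L_BQL_H)=(1-\nu)\tau(BH),\\
\tr(Q^{-1}L_BQL_H)=\tau(B\,EH).
\end{gather*}
So the middle term is $-\nu\tau(BK)-\tau(By)$, and the last is $(2-\nu)\tau(x)+(1-\nu)\tau(BK^+)+\tau(Bx)$. Their sum is
\[
(2-\nu)\tau(x)+\tau\big(B((2-\nu)x-\nu y-K)\big).
\]
Substituting $B=-\nu+\zeta$, we get
\[
\tr DV=(1-\nu)(2-\nu)\tau(x)+\nu(1+\nu)\tau(y)+\err_\lambda(g).
\]
Together with \eqref{xiV} and \eqref{s0}, Lemma 1.3 now reads
\[
\tau(d\,Ag)+(\lambda-\lambda_0)\,\tau\Big(y-\frac x{\lambda\lambda_0}\Big)=\beta^{-1}\err_\lambda(g).
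\]
It remains to insert $y=(g+q^2Ag)/(1+q^2)$ and $x=(Ag-g)/(1+q^2)$.
\end{proof}

We use only $g=1$ and $g=d$. The term containing $Dg$ vanishes for the first. For the second, the symmetry of $A$ removes its leading part.

\begin{lemma}
For $\lambda\in\Omega$,
\[
\tr((1-\lambda\theta)G\,Dd)=(1-\nu)\tau(\zeta d)+O\big(N^{-2}(\epsilon^2+m)(\epsilon+m)^{1/2}\big).
\]
\end{lemma}

\begin{proof}
Apply \eqref{energy} in $L^2M\otimes L^2M$. By Lemma 3.1, $\tr A=(1-\nu)\tau(\zeta)$, so
\begin{equation}\label{A2}
\|A\|_2^2+m\|GE\|_2^2\lesssim\re\tr A\lesssim N^{-2}(\epsilon+m).
\end{equation}
Since $Dd=Ds=E\,Ds$, we must compute the trace of $Ds\,(1-\lambda\theta)GE$. We have
\[
(1+\theta)(1-\lambda\theta)GE=(1-\theta)A+2(1-\lambda)\theta GE.
\]
Hence \eqref{Ds} gives
\[
Ds\,(1-\lambda\theta)GE=\mathcal TA+(1-\lambda)E(R_{z^*}\theta-L_z)GE,
\]
where $\mathcal T=\frac12E(R_{z^*}(1-\theta)+L_z(1-\theta^{-1}))E$. As $\|EL_z\|_2=\|ER_{z^*}\|_2=\epsilon/N$, the trace of the second summand is $O(m\epsilon N^{-1}\|GE\|_2)$. By \eqref{A2}, this is within the stated error.

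For a vector $X$ in the bimodule,
\[
2\mathcal TX=X\,E(z^*)+E(z)X-\frac1N\sum_{i,j}\big(u_{ij}^*Xu_{ij}^*+u_{ij}Xu_{ij}-2u_{ij}^*Xu_{ij}\big).
\]
Therefore
\[
(\mathcal T+\mathcal T')X=sX+Xs-\frac1N\sum_{i,j}(u_{ij}-u_{ij}^*)X(u_{ij}-u_{ij}^*).
\]
The last term defines an element of $E\mathcal DE$ with $2$-norm at most $\epsilon^2/N$. Since $A'=A$,
\[
\tr(\mathcal TA)=\tfrac12\tr((\mathcal T+\mathcal T')A)=\tr(L_sA)+O(\epsilon^2N^{-1}\|A\|_2).
\]
By Lemma 3.1, $\tr(L_sA)=(1-\nu)\tau(\zeta s)$. Now use \eqref{A2}, $s=d+s_0$, $|s_0|\lesssim m$ and \eqref{zeta}.
\end{proof}

Put
\[
\mathcal E_1=\sup_\Omega|\err_\lambda(1)|,\qquad\mathcal E_d=\sup_\Omega|\err_\lambda(d)|,\qquad\mathcal E=\mathcal E_1+\beta\mathcal E_d.
\]

\begin{lemma}
We have $\beta|\tau(d)|\lesssim\mathcal E$. If $\beta\geq1$, then for $\lambda\in\Omega$ we also have
\[
|Gd|_2^2+\beta|Ad|_2^2\lesssim\mathcal E_d,\qquad|G1|_2^2\lesssim\min(\beta,\,1+\beta\mathcal E).
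\]
\end{lemma}

\begin{proof}
The function $F(\lambda)=\tau(d\,A_\lambda d)$ is holomorphic on the unit disc, and $\re F\geq0$ by \eqref{energy}. Since $t(\lambda_0)=0$, equation \eqref{main} gives $|F(\lambda_0)|\leq\mathcal E_d/\beta$. The Borel--Carath\'eodory inequality, on the disc of radius $m$ about $\lambda_0$, then gives $|F|\leq3\mathcal E_d/\beta$ on $\Omega$. With \eqref{energy}, this proves the bounds on $Gd$ and $Ad$.

On $\partial\Omega\setminus\{0\}$ we have $|t|\gtrsim m/\lambda_0\asymp\beta^{-1}$. So \eqref{main} with $g=d$ and the maximum principle give
\[
|\tau(Ad)-a\,\tau(d)|\lesssim\mathcal E_d\qquad\text{on }\Omega.
\]
Now take $g=1$ in \eqref{main}, noting that $\tau(d\,A1)=\tau(Ad)$ because $A'=A$. At $\lambda_0$ we get $|\tau(Ad)|\leq\mathcal E_1/\beta$. As $a(\lambda_0)\geq1$, it follows that $\beta|\tau(d)|\lesssim\mathcal E$.

Consequently $\beta|\tau(Ad)|\lesssim\mathcal E$ throughout $\Omega$. Using \eqref{main} with $g=1$ and the maximum principle again, we get $|\tau(A1)-a|\lesssim\mathcal E$ on $\Omega$. We also have $a=2/(1-q^2)+O(m)$ there. By \eqref{energy}, $\|A\|\lesssim1$ and
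\[
m|G1|_2^2\lesssim\re\tau(A1)-\frac{1-q^2}2|\tau(A1)|^2\lesssim\min(1,\,m+\mathcal E).\qedhere
\]
\end{proof}

\begin{corollary}
For all $\beta\geq N^{-2}$, we have $\beta|\tau_\beta(s)-s_0|\lesssim\mathcal E\lesssim N^{-2}$. In particular, $\epsilon^2\lesssim\beta^{-1}$.
\end{corollary}

\begin{proof}
The norms of $x$, $y$ and $g$ are at most $2|K|_2$. So \eqref{zeta} and Lemma 3.3 give
\[
\mathcal E_1\lesssim N^{-2}(\epsilon+m)\sup_\Omega|G1|_2,\qquad
\mathcal E_d\lesssim N^{-2}\Big((\epsilon+m)\sup_\Omega|Gd|_2+\epsilon^2+m\Big).
\]
If $\beta\leq1$, both right sides are $O(N^{-2})$. If $\beta\geq1$, insert $|G1|_2\lesssim\sqrt\beta$ and $|Gd|_2\lesssim\sqrt{\mathcal E_d}$ to get $\mathcal E\lesssim N^{-2}(1+\beta\epsilon^2)$. But $\beta\epsilon^2=2\beta s_0+2\beta\tau(d)\lesssim1+\mathcal E$. Since $N$ is large, the term $N^{-2}\mathcal E$ can be absorbed on the left.
\end{proof}

\section{The mean penalty for large $\beta$}

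Inserted in \eqref{integrate}, Corollary 3.5 leaves an error $N^{-2}\log\beta$. We must let $\beta\to\infty$ with $N$ fixed, so we need the following improvement. The idea is that only the part of $z$ near the point $-1$ in the spectrum of $\theta$ contributes to $\mathcal E$, and this part is in turn controlled by $\mathcal E$.

\begin{lemma}
There are absolute constants $C_0,c_0>0$ such that $\beta|\tau_\beta(s)-s_0|\lesssim\beta^{-c_0}$ whenever $\beta\geq N^{C_0}$.
\end{lemma}

\begin{proof}
Let $\beta\geq N$ and $\beta^{-1}\leq\eta\leq1/2$. Put $\mu=1-\eta$ and
\[
\delta=\eta^{1/2}+(N/\eta)^C\beta^{-1/4},
\]
with $C$ a sufficiently large absolute constant. We show that $\mathcal E\lesssim\delta$. Taking $\eta$ to be a small negative power of $\beta$ then proves the lemma.

Since $\xi^*=-\xi$, Lemma 1.3 gives, for admissible $\mathcal B$ and a field $H$,
\begin{equation}\label{ibp}
\frac\beta2\langle\xi,\mathcal BH\rangle=\tr(\mathcal B\,DH)+O([\mathcal B]\,|H|_2).
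\end{equation}
Apply this to $\mathcal B^*\mathcal B$ and $H=\xi$. By \eqref{Ds} and $\epsilon\lesssim\beta^{-1/2}$,
\begin{equation}\label{white}
\frac\beta2|\mathcal B\xi|_2^2=\|\mathcal B(1+\theta^{-1})\|_2^2+O([\mathcal B]^2\beta^{-1/2}).
\end{equation}

Let $\mathcal R=\mu(1+\mu\theta^{-1})^{-1}$ and $z_0=\eta(1+\mu\theta^{-1})^{-1}z$. Then
\[
z=z_0+\mathcal R\xi,\qquad|z_0|_2^2=\epsilon^2-\mu^{-1}|\mathcal R\xi|_2^2,
\]
the second identity because $|1+\mu\theta|^2=\eta^2+\mu\Delta$. By \eqref{white} and Corollary 2.3 with $p=\eta^2/\mu$, we have $\beta\mu^{-1}|\mathcal R\xi|_2^2\geq2\kappa-O(\delta)$. On the other hand, $\beta\epsilon^2=2\kappa+2\beta\tau(d)+O(\beta^{-1})$. The terms $2\kappa$ cancel, and we obtain
\begin{equation}\label{z0}
\beta|z_0|_2^2\lesssim\mathcal E+\delta.
\end{equation}

Now let $\lambda\in\Omega$ and $g\in\{1,\beta d\}$. Lemma 3.4, Corollary 3.5 and \eqref{Ds} give
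\begin{equation}\label{apriori}
|K|_2^2\lesssim1+\beta\mathcal E\lesssim\beta,\qquad|\tau(g)|+|Ag|_2\lesssim1,\qquad|g|_2+\|Dg\|_2\lesssim\sqrt\beta.
\end{equation}
By Lemma 3.3, $\err_\lambda(g)=\tau(\zeta Y)+O(\delta)$. Here $Y=(2-\nu)x-\nu y-K$ if $g=1$, and $(1-\nu)g$ is added to this if $g=\beta d$. Decompose
\[
\zeta=\gamma+\mathcal Lz_0+\mathcal L\mathcal R\xi.
\]
We have $|\tau(Y)|\lesssim|\tau(g)|+|Ag|_2\lesssim1$, so the first summand contributes $O(\delta)$ to $\tau(\zeta Y)$. By \eqref{z0} and \eqref{apriori}, the second contributes at most
\[
CN^{-2}|z_0|_2|K|_2\lesssim N^{-2}(\mathcal E+\delta).
\]

For the third, use $x=q^{-2}(EK-g)$ to write $Y=\mathcal SK+bg$, where $\mathcal S\in\mathrm{span}\{1,E\}$, $b\in\mathbb R$ and $\|\mathcal S\|+|b|\lesssim N^2$. The resolvent identity gives $\lambda K=\mu G_\mu g+(\lambda-\mu)G_\mu K$. Put
\[
\mathcal B_1=G_\mu'\mathcal S\mathcal L\mathcal R,\qquad\mathcal B_0=\frac\mu\lambda\mathcal B_1+b\mathcal L\mathcal R.
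\]
These are admissible, with $[\mathcal B_i]$ bounded by an absolute power of $N/\eta$, and
\[
\tau\big((\mathcal L\mathcal R\xi)Y\big)=\tau\big((\mathcal B_0\xi)g\big)+\frac{\lambda-\mu}\lambda\,\tau\big((\mathcal B_1\xi)K\big).
\]
The first term has modulus $|\langle\xi,\mathcal B_0^*g\rangle|$, which is $O(\delta)$ by \eqref{ibp} and \eqref{apriori}.

For the second term, $Q\theta$ is a contraction, so $(1-\mu^2)G_\mu^*G_\mu\leq G_\mu+G_\mu^*-1$. Lemma 2.2 then gives $\|G_\mu\|_2^2\lesssim\eta^{-1}$. Both $\mathcal S\mathcal L$ and $\mathcal R(1+\theta^{-1})$ have norm $O(1)$, so \eqref{white} yields $\beta|\mathcal B_1\xi|_2^2\lesssim\eta^{-1}+\delta^2$. As $|\lambda-\mu|\lesssim\eta$ and $|K|_2\lesssim\sqrt\beta$, the second term is $O(\delta)$ too.

Altogether $\mathcal E\lesssim N^{-2}\mathcal E+\delta$, and so $\mathcal E\lesssim\delta$.
\end{proof}

From now on put $\sigma=\sqrt{2/\beta}$ and $\ell_N=N^{-2}\log N$.

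\begin{corollary}
For all $\beta\geq N^2$,
\[
\Phi(\beta)=\kappa\log\sigma-\tfrac12+O(\ell_N).
\]
Moreover $\tau_\beta\to\varphi$ as $\beta\to\infty$.
\end{corollary}

\begin{proof}
Let $e(b)=\sqrt{1+b^{-2}}-b^{-1}$. At the parameter value $b$,
\[
s_0=1-e(b)-\frac1{N^2b}+O\big(N^{-2}\min(b^{-1},b^{-2})\big).
\]
Enlarge $C_0$ so that $C_0c_0\geq2$. In \eqref{integrate}, use $0\leq s\leq2$ for $b\leq N^{-2}$, Corollary 3.5 for $N^{-2}\leq b\leq N^{C_0}$, and Lemma 4.1 for larger $b$. We get
\[
\Phi(\beta)=-\frac12\int_0^\beta(1-e(b))\,db+\frac{\log\beta}{2N^2}+O(\ell_N).
\]
Since $b=2e(b)/(1-e(b)^2)$, the first term equals
\[
-\frac\beta2(1-e(\beta))+\frac12\log(1-e(\beta)^2)=-\frac12+\log\sigma+O(\beta^{-1}).
\]
This proves the formula. Every limit point of $\tau_\beta$ is invariant and has $\epsilon=0$, so it is $\varphi$ by Lemma 1.2.
\end{proof}

\section{The $1$-bounded entropy of $L^\infty(O_N^+)$}

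For $\Gamma\subset\mathrm U(n)$, let $K_\rho(\Gamma)$ be the least number of $|\cdot|_2$-balls of radius $\rho$, with centers in $\mathrm U(n)$, that cover $\Gamma$. Define $K_\rho^{orb}(\Gamma)$ in the same way, using $\rho$-neighborhoods of orbits for conjugation by $1\otimes\mathrm U(k)$. Put
\[
\mathbb K(\rho)=\inf_{\mathcal O\ni\varphi}\ \limsup_{k\to\infty}\ k^{-2}\log K_\rho(\Gamma_k(\mathcal O)),
\]
and define $\mathbb K^{orb}(\rho)$ likewise. Then
\[
h_N:=h(L^\infty(O_N^+))=\sup_{\rho>0}\mathbb K^{orb}(\rho).
\]
Indeed, this is the definition of $h$ in [10, Section 2.2], except that bounded selfadjoint tuples are used there. Taking polar parts, and taking real parts of the blocks, pass between the two kinds of microstates. These operations move points arbitrarily little when the neighborhoods are small. By [9, Theorem A.9], $h$ does not depend on the generators.

The first lemma is Jung's comparison [13, Lemmas 2.1 and 2.2]. We repeat the argument to keep track of $N$.

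\begin{lemma}
For $0<\rho<1$ and $\rho_0>2\rho$,
\[
\mathbb K^{orb}(\rho_0)+\log\frac c{N\rho}\leq\mathbb K(\rho)\leq h_N+\log\frac C\rho.
\]
\end{lemma}

\begin{proof}
By [20], $\mathrm U(k)$ has an operator norm $\rho/4$-net with at most $(C/\rho)^{k^2}$ elements. Conjugating an orbital $\rho/2$-cover by this net gives the upper bound.

For the lower bound, $\Gamma_k(\mathcal O)$ contains at least $K^{orb}_{\rho_0}(\Gamma_k(\mathcal O))$ orbits at mutual distance at least $\rho_0$. No $\rho$-ball meets two of them. Suppose that one of them is covered by $J$ balls. The map $U\mapsto\re\sum_iu_{ii}$ is $N$-Lipschitz, and it sends this orbit onto the unitary orbit of an almost semicircular matrix. If $\mathcal O$ is small enough, then $J$ balls of radius $2N\rho$ cover all sufficiently good microstates of a standard semicircular element. That element has finite free entropy, so comparing volumes gives $J\geq(c/N\rho)^{k^2}$ for large $k$.
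\end{proof}

We need two classical limits. Let $\mathrm{vol}$ be Riemannian volume for $|\cdot|_2$. Then, as $n\to\infty$,
\begin{gather}
n^{-2}\log\mathrm{vol}\,\mathrm U(n)=\tfrac12\log(2\pi/n^2)+\tfrac34+o(1),\label{vol}\\
n^{-2}\log\int e^{-n^2|V-1|_2^2/2T}\,d\mathrm{Haar}(V)\longrightarrow\tfrac12\log T-\tfrac34\qquad(0<T\leq1).\label{GW}
\end{gather}
The first follows from the Hilbert--Schmidt volume $(2\pi)^{n(n+1)/2}/\prod_{j<n}j!$. The second is the formula of Gross and Witten [8]; see [11, Chapter 5].

\begin{lemma}
$h_N\leq N^2/4+C\log N$.
\end{lemma}

\begin{proof}
Fix a real polynomial $f$ such that $\kappa\leq f(r)\sqrt{r+N^{-4}}\leq1$ on $[0,4]$. For $U\in\mathrm U(n)$, let $S$ be an $n\times n$ GUE matrix, normalized so that $|S|_2^2$ has mean $1$. Put
\[
H=\sigma f(\Delta)S,\qquad\tilde U=e^{iH}U.
\]
The matrix $H$ is selfadjoint. With probability tending to $1$, we have $|H|_2\leq2N^2\sigma$, and the operator norm of $H$ is $O_N(\sigma)$.

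Let $\tilde\tau$ be the law of the same expression when $U$ has law $\varphi$ and $S$ is a semicircular element free from $M_N(M)$. By asymptotic freeness [22], each neighborhood $\tilde{\mathcal O}$ of $\tilde\tau$ has the following property for some neighborhood $\mathcal O$ of $\varphi$: for large $k$ and all $U\in\Gamma_k(\mathcal O)$, we have $\tilde U\in\Gamma_k(\tilde{\mathcal O})$ with probability at least $3/4$.

The law $\tilde\tau$ is invariant. Indeed, the entries of $S$ are free from $M$, and their only nonzero free cumulants are $\tau(S_{ab}S_{cd})=\delta_{ad}\delta_{bc}/N$. By the moment-cumulant formula, the joint moments of the entries of $S$ and $U$ are combinations of noncrossing pairings of the row indices and of the column indices, where both indices of $S$ count as row indices. So they are preserved by $(S,U)\mapsto(vSv^*,vUw)$, and this substitution sends $\tilde U$ to $v\tilde Uw$.

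Under $\varphi$ we have $U=\bar U$, so
\[
\big|\tilde U-\overline{\tilde U}\big|_2=|(1+\theta)H|_2+O_N(\sigma^2)\leq\sigma+O_N(\sigma^2).
\]
Hence $\frac\beta2\tilde\tau(s)\leq\frac12+O_N(\sigma)$, and Corollary 4.2 gives, for large $\beta$,
\begin{equation}\label{chiup}
\chi(\tilde\tau)\leq\kappa\log\sigma+O(\ell_N).
\end{equation}

Now fix $U\in\Gamma_k(\mathcal O)$. The density of $H$ on the selfadjoint matrices is
\[
\exp\Big(-n^2\big(\tfrac12\log(2\pi/n^2)+\log\sigma+\tr\log f(\Delta)+\tfrac12|S|_2^2\big)\Big).
\]
Here $|S|_2\to1$ in probability. Also $\tr\log f(\Delta)=O(\ell_N)$ when $\mathcal O$ is small, by Corollary 2.3 and continuity in the law. On selfadjoint matrices of operator norm $O_N(\sigma)$, the map $H\mapsto e^{iH}$ is injective and has Jacobian $\exp(O_N(\sigma^2)n^2)$. By \eqref{vol}, for large $\beta$ and then large $k$, the part of $\Gamma_k(\tilde{\mathcal O})$ within $2N^2\sigma$ of $U$ has Haar measure at least
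\[
\exp\big(n^2(\log\sigma-\tfrac14-O(\ell_N))\big).
\]
Let $U$ run over a maximal $\rho$-separated subset of $\Gamma_k(\mathcal O)$, with $\rho=5N^2\sigma$. These parts are then disjoint, so
\[
\chi(\tilde\tau)\geq N^{-2}\mathbb K(\rho)+\log\sigma-\tfrac14-O(\ell_N).
\]
Comparing with \eqref{chiup}, we get $\mathbb K(\rho)\leq N^2/4+\log(1/\rho)+O(\log N)$ for all sufficiently small $\rho$. Lemma 5.1 now bounds $\mathbb K^{orb}(\rho_0)$ for every $\rho_0$.
\end{proof}

For the lower bound we must show that the volume found in Corollary 4.2 does not lie in too few balls. We bound Fisher information along the heat flow by testing against the defining relations, as Shlyakhtenko does in [19], but we keep the constant term.

\begin{lemma}
$h_N\geq N^2/4-C\log N$.
\end{lemma}

\begin{proof}
Put $T=N^{-40}$ and $\rho=N^{-2}\sqrt T$. Given an open set $\mathcal O\ni\varphi$, take $\beta$ so large that $\tau=\tau_\beta\in\mathcal O$ and $t_1:=N^4\sigma^2<T$. Write $\Ent$ for $n^{-2}$ times differential entropy relative to Haar measure.

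Choose neighborhoods in $\mathcal O$ shrinking to $\tau$, and let $U$ be uniformly distributed on their microstate spaces. Along a suitable sequence of sizes $k$, the law of $U$ tends to $\tau$ and $\liminf\Ent(U)\geq\chi(\tau)$. All limits below are along this sequence.

Let $W_t$ be an independent Brownian motion on $\mathrm U(n)$, whose generator is $(2n^2)^{-1}$ times the Laplacian. Put $Y_t=W_tU$. The mean of $|W_t-1|_2^2$ is at most $t$. Condition on the point nearest to $U$ in a minimal $\rho$-cover of $\Gamma_k(\mathcal O)$. The mean squared distance from $Y_T$ to that point is at most $T(1+N^{-2})^2$. So Gibbs' inequality and \eqref{GW} give
\begin{equation}\label{entup}
\Ent(Y_T)\leq n^{-2}\log K_\rho(\Gamma_k(\mathcal O))+\tfrac12\log T-\tfrac14+O(N^{-2})+o(1).
\end{equation}

For a lower bound, let $f_t$ be the density of $Y_t$. De Bruijn's identity says that $\frac d{dt}\Ent(Y_t)$ is the mean of $\frac12n^{-4}|\nabla\log f_t|_2^2$. Completing the square and integrating by parts, we see that this is at least the mean of
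\begin{equation}\label{test}
\tr DV-\tfrac12|V|_2^2
\end{equation}
at $Y_t$, for any smooth skew-adjoint matrix function $V$. Take
\[
V=t^{-1}(\Delta+p)^{-1}\xi,\qquad p=\max(\sigma^2/t,\ t^{1/10}).
\]
For fixed $\beta$, \eqref{test} is a continuous function of the law, bounded uniformly for $0<t\leq T$. So we may pass to the limit in $k$.

By [2] and [3], $Y_t$ converges in law to $w_tU$, where $w_t$ is a free unitary Brownian motion, free from $M_N(M)$, with $\|w_t-1\|\lesssim\sqrt t$. Its stochastic differential equation gives $|w_t-1-i\sqrt tS|_2\lesssim t$, for a standard semicircular $S$ free from $M_N(M)$. Write $\Delta_t,z_t,\xi_t$ for the objects attached to $w_tU$, and $\Delta,z,\xi$ for those attached to $U$. Then $\|\Delta_t-\Delta\|\lesssim\sqrt t$. Since $Y\mapsto Y-\bar Y$ is real linear and bounded for $|\cdot|_2$, we also have
\[
z_t=z+i\sqrt t(1+\theta)S+O(t+\epsilon\sqrt t),\qquad\xi_t=\xi+i\sqrt t\,\Delta S+O(t+\epsilon\sqrt t)
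\]
in $|\cdot|_2$. As $\epsilon\lesssim\sigma\leq\sqrt{tp}$, we have $(\epsilon+\sqrt t)(p^{-1}+p^{-2})\lesssim t^{3/10}$. So the resolvent identity, \eqref{Dtheta} and \eqref{Ds} yield
\begin{align*}
t\,\tr DV&=\tr\frac\Delta{\Delta+p}+O(t^{3/10}),\\
tV&=(\Delta+p)^{-1}\xi+i\sqrt t\,\frac\Delta{\Delta+p}S+O(t^{4/5}).
\end{align*}
The two main terms in the second line have norm $O(\sqrt t)$. They are orthogonal, because $S$ generates a coarse $M_N(M)$-bimodule orthogonal to $M_N(M)$. Thus the limit of \eqref{test} is
\[
\frac1{2t}\tr\Big(1-\frac{p^2}{(\Delta+p)^2}\Big)-\frac1{2t^2}\Big\langle z,\frac\Delta{(\Delta+p)^2}z\Big\rangle+O(t^{-7/10}).
\]

Integrate this over $[0,T]$. The error contributes $O(N^{-2})$. Since $tp\geq\sigma^2$ and $\int_0^\infty r(tr+\sigma^2)^{-2}dt\leq\sigma^{-2}$ for $r\geq0$, the subtracted term contributes at most $\epsilon^2/2\sigma^2=\frac\beta2\tau(s)$.

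It remains to integrate the first term. On $[0,t_1]$ we have $p=\sigma^2/t$, and by Corollary 2.3 the integral there is
\[
\frac12\tr\log(1+N^4\Delta)+\frac12\tr\frac{N^4\Delta}{1+N^4\Delta}=\frac12\log N^4+\frac12+O(\ell_N).
\]
On $[t_1,T]$, Corollary 2.3 bounds the integrand below by $(\kappa-C\sqrt p)/2t$. The integral there is therefore at least $\frac\kappa2\log(T/t_1)-O(N^{-2})$. Adding these and using Corollary 4.2, we obtain
\[
\liminf\Ent(Y_T)\geq\Phi(\beta)+\frac\kappa2\log\frac T{\sigma^2}+\frac12-O(\ell_N)\geq\frac12\log T-O(\ell_N).
\]
Compare this with \eqref{entup}. Since $\mathcal O$ was arbitrary, $\mathbb K(\rho)\geq N^2/4-O(\log N)$. As $\rho=N^{-22}$, Lemma 5.1 completes the proof.
\end{proof}

Lemmas 5.2 and 5.3 together give the main result.

\begin{theorem}
There are absolute constants $C$ and $N_1$ such that, for all $N\geq N_1$,
\[
\Big|\,h(L^\infty(O_N^+))-\frac{N^2}4\Big|\leq C\log N.
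\]
\end{theorem}

\section{Applications to the isomorphism problem}

\begin{corollary}
There is an $N_0$ such that, whenever $N\geq N_0$, $N'\geq3$ and $N'\neq N$, the factors $L^\infty(O_N^+)$ and $L^\infty(O_{N'}^+)$ are not isomorphic.
\end{corollary}

\begin{proof}
By Theorem 5.4, $h_{N+1}-h_N=N/2+O(\log N)$. So $h_N$ increases strictly to infinity from some $N_2$ on. By [5], $L^\infty(O_{N'}^+)$ is strongly $1$-bounded for every $N'\geq3$, which means that $h_{N'}<\infty$ [9, Proposition A.16]. Choose $N_0\geq N_2$ such that $h_{N_0}>h_{N'}$ for all $3\leq N'<N_2$. An isomorphism of $\mathrm{II}_1$-factors preserves the trace, and hence preserves $h$.
\end{proof}

\begin{corollary}
For $N$ and $N'$ as in Corollary 6.1, the reduced $C^*$-algebras of $O_N^+$ and $O_{N'}^+$ are not isomorphic.
\end{corollary}

\begin{proof}
The Haar state is the only tracial state on each of them [21, Section 7]. An isomorphism would therefore extend to the von Neumann algebras.
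\end{proof}

\begin{corollary}
For all sufficiently large $N$, we have $0<h(L^\infty(O_N^+))<\infty$, and $L^\infty(O_N^+)$ has trivial fundamental group.
\end{corollary}

\begin{proof}
The first assertion follows from Theorem 5.4. For the second, the amplifications of a $\mathrm{II}_1$-factor $P$ satisfy $h(P^t)=t^{-2}h(P)$ [10, Proposition 1.3].
\end{proof}

\end{document}
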